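\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tet}{\vartheta}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Hom}{\operatorname{Hom}}
\allowdisplaybreaks

\begin{document}

\title[Supercharacters and cutoff]{Supercharacters and cutoff for the random walk on the finite unitriangular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the random walk on the unitriangular group $U_n(q)$ which adds a random multiple of a row to the row above it, and prove that it has a total variation cutoff as $n\to\infty$, for every fixed prime power $q$. This answers a question of Ganguly and Martinelli. We also identify the cutoff time as the time at which the entropy reaches $(1-o(1))\log|U_n(q)|$: until then, the walk is confined to a set of density $q^{-cn^2}$. The proof decomposes the law of the walk according to supercharacters. In particular, we show that, once an event of small probability is discarded, running the walk for a time proportional to $n$ contracts every large supercharacter by a power of its degree.
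\end{abstract}

\maketitle

\section{Introduction}

This paper takes up the application by which Andr\'e and Neto motivate supercharacter theories in \cite{AN}, namely the random walk on the unitriangular group $U=U_n(q)$. Throughout, $q$ is a fixed prime power and $n$ tends to infinity. The walk starts at the identity, and each row $i<n$ receives, at rate one, a uniformly random multiple of row $i+1$. Let $\mu_t$ be its law at time $t$, let $\pi$ be the uniform law, and let $\tv(t)$ be the total variation distance between them. The time $t_n$ at which $\tv$ equals $1/2$ is known to be of order $n$. We prove that the following hold for every $0<\delta<1$:
\begin{enumerate}
\item[(C1)] $\tv((1+\delta)t_n)\to0$;
\item[(C2)] there are a constant $c=c(q,\delta)>0$ and sets $S_n\subseteq U$ such that $\pi(S_n)\le q^{-cn^2}$ and $\mu_{(1-\delta)t_n}(S_n)\to1$.
\end{enumerate}
Thus $\tv$ falls from $1-o(1)$ to $o(1)$ in time $o(t_n)$; that is, the walk has a {\it cutoff}. (By \cite{CS}, the same is then true in discrete time.) Property (C2) says more than cutoff requires. Together with (C1), it shows that $t_n$ is, up to $o(n)$, the time at which the entropy of $\mu_t$ reaches $(1-o(1))\log|U|$. It also shows that the matrix mixes no earlier if any $o(n^2)$ of its entries are ignored.

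Stong \cite{St} showed that the spectral gap of the walk stays bounded away from zero, and Coppersmith and Pak \cite{CP} found the order of the mixing time when $q$ is large compared with $n$. For a fixed prime $q$, the order was found by Peres and Sly \cite{PS}. A single column performs the East process, whose cutoff is due to Ganguly, Lubetzky and Martinelli \cite{GLM}. Ganguly and Martinelli \cite{GM} extended this to a bounded or slowly growing number of columns, and asked whether the whole matrix has a cutoff \cite[Section~2.2]{GM}. Cutoff on unitriangular groups has also been established for random generating sets \cite{HO}, for certain conjugation invariant walks \cite{H}, and for $\pm1$ steps in dimensions at most logarithmic in the modulus \cite{HHS}. For mixing bounds with a general modulus, see \cite{NS}.

The supercharacters of $U$ are due to Andr\'e \cite{A1,A2} and Yan \cite{Y}, and were axiomatized by Diaconis and Isaacs \cite{DI}. Arias-Castro, Diaconis and Stanley \cite{ADS}, and later Nestoridi \cite{N}, applied them to walks of this kind by comparison with a walk on superclasses. Such comparisons bound the $L^2$ distance, which cannot locate $t_n$. Indeed, with probability $e^{-t}$ the middle row is never updated, and the walk stays in a subgroup of index about $q^{n^2/4}$. We therefore discard rare events before passing to $L^2$. For the measure which remains we prove a contraction estimate on each supercharacter, which disposes of those of degree at least $q^{\eps n^2}$. Those of smaller degree are controlled through the action of the walk on small families of rows and columns.

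Apart from the basic theory of supercharacters, we quote two results: the existence of a speed for the East front \cite{B,GLM}, and the level inequality of Evra, Kindler and Lifshitz \cite{EvKL}, which builds on \cite{ElKL}. Several ideas are also borrowed. Conditioning on the history of the lower rows is the method of \cite{PS}. The use of multiplicities to bound operator norms goes back to Sarnak and Xue \cite{SX}, and is combined with level inequalities for $SL_n(q)$ in \cite{EvKL}. The greedy decomposition in Section~\ref{sec:level} is of the kind used in \cite{GPW,KZ}. Concentration of information as a route to cutoff is a theme of Salez \cite{Sa}. We do not show that $t_n/n$ converges, and we do not treat the symplectic and orthogonal groups of \cite{AN}.

Section~\ref{sec:walk} fixes the notation and collects what we need about a single column. In Section~\ref{sec:sup}, we recall the supercharacters and bound the degrees of their constituents, and in Section~\ref{sec:est} we prove the contraction estimates. In Section~\ref{sec:sat}, we show that the walk is concentrated in the rank metric, and deduce that its density at time $t_n$ is essentially at most $q^{o(n^2)}$. Sections~\ref{sec:frames} and~\ref{sec:equi} concern small families of rows and columns, and their results are applied in Section~\ref{sec:level} to the supercharacters of small degree. Properties (C1) and (C2) are proved in Section~\ref{sec:cutoff}.

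\section{The random walk}\label{sec:walk}

We write $\F=\F_q$. Logarithms and entropies are to base $q$, all constants may depend on $q$, and inequalities are asserted for large $n$. ``With high probability'' means with probability $1-o(1)$. Norms of functions refer to the uniform probability measure.

For an interval $I$ of indices, taking the $I\times I$ submatrix is a homomorphism, so $U$ acts on the space $\F^I$ of columns. The restriction $y\mapsto y|_{(i,n]}$ commutes with this action. For real $h$, let $W_h$ be the space of columns which vanish in all positions $\le h$. The {\it pivot} of a non-zero column is the position of its first non-zero entry. The pivots of a subspace $E$ are those of its non-zero vectors, and the other positions are its {\it gaps}. Exactly $\dim(E\cap W_h)$ pivots of $E$ exceed $h$. For $m\le n$, every orbit of $U_m(q)$ on $m\times r$ matrices contains a matrix with at most $r$ non-zero rows. Hence
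\begin{equation}\label{eq:orbits}
U_m(q)\text{ has at most }((n+1)q^r)^r\text{ orbits on }\F^{m\times r}.
\end{equation}

The {\it edge} $i$ joins the indices $i$ and $i+1$. Each edge {\it rings} at the times of an independent Poisson process of rate one, and each ring has an independent uniform {\it label} $a\in\F$. A ring of edge $i$ multiplies the current matrix on the left by $1+ae_{i,i+1}$. This defines $X_t$, with $X_0=1$. Reversing time and negating the labels shows that $X_t^{-1}$ also has law $\mu_t$. Reflecting the indices shows that, for a row $u$, the process $uX_t^{-1}$ is the mirror image of the process $X_ty$ for a column $y$. So every definition and statement about columns has a {\it mirror} version for rows.

Suppose that the edges are indexed by $\mathbb Z$, and that $y\ne0$ has finite support. The pattern of zeros of $X_ty$ is then the East process with parameter $1/q$, and the pivot is its front.

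\begin{theorem}[\cite{B}; {\cite[Theorems~1 and~3.1]{GLM}}]\label{thm:east}
There is $v>0$ such that the expected decrease of the pivot in time $T$ is $vT+o(T)$ as $T\to\infty$, uniformly in $y$.
\end{theorem}

We say that a column $y$ is {\it detected at $i$} during a time interval if $(X_\tau y)_{i+1}\ne0$ at some ring $\tau$ of edge $i$ in that interval. This depends only on $y|_{(i,n]}$.

\begin{lemma}\label{lem:front}
Let $0\ne y\in\F^{(i,n]}$, and let $i+\ell_t$ be the pivot of $X_ty$. Fix $\zeta,A>0$.
\begin{enumerate}
\item[(a)] If $t\le An$, then $\PP(\ell_t>(\ell_0-vt)_++\zeta n)\le e^{-cn}$, where $c=c(\zeta,A)>0$.
\item[(b)] The probability that $y$ is not detected at $i$ during $[0,t]$ is at most $Ce^{C\ell_0-\gamma t}$, where $C,\gamma>0$ depend only on $q$.
\item[(c)] If $t\le An$, then with high probability the $(j,k)$ entries of $X_t$ and $X_t^{-1}$ vanish whenever $k-j>vt+\zeta n$.
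\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<\eps<v/4$, and choose $T$ so that the error in Theorem~\ref{thm:east} is at most $\eps T$. The pivot moves by steps $\pm1$ at rate at most $2$, and behaves as on $\mathbb Z$ until it reaches $i+1$. Hence, for small $\lambda>0$ and large $\ell_*$, we have
$$\EE e^{\lambda\ell_T}\le e^{\lambda\ell_0-\lambda(v-2\eps)T}\ \text{ if }\ell_0>\ell_*,\qquad \EE e^{\lambda\ell_T}\le C\ \text{ if }\ell_0\le\ell_*.$$
Iteration gives $\EE e^{\lambda\ell_t}\le C'(e^{\lambda\ell_0-\lambda(v-2\eps)t}+1)$, and (a) follows on taking $\eps$ small.

If $\ell_0\le\ell_*$, the probability of detection by time $T$ is bounded below. So, for a large constant $B$, the expectation of $e^{\lambda\ell_T}+B$ on the event of no detection is at most $(1-c)(e^{\lambda\ell_0}+B)$, for every $y$. Iteration gives (b).

The same exponential estimate, in the opposite direction, shows that with high probability the pivot of a given column decreases by less than $vt+\zeta n/3$. Apply this to an independent uniform column supported on $[k,n]$. If the submatrix of $X_t$ with rows $\le j$ and columns $\ge k$ is non-zero, the image of that column has pivot $\le j$ with probability at least $1/2$. Letting $j$ and $k$ run over a grid of mesh $\zeta n/3$, we obtain (c).
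\end{proof}

The next observation is due to Peres and Sly.

\begin{lemma}\label{lem:ps}
Fix a finite sequence of rings, give them independent uniform labels, and let them act on a matrix $M$. Let $M'_i$ be the final value of row $i$, and let $R_i$ be the span of the values taken by row $i+1$ at the rings of edge $i$. Then, for any linear maps $p_i$, vectors $z_i$ and numbers $r_i$,
$$\PP\big(p_i(M'_i)=z_i\text{ and }\dim p_i(R_i)\ge r_i\text{ for all }i\big)\le q^{-\sum r_i}.$$
\end{lemma}

\begin{proof}
The labels on the edges $>i$ determine $R_i$ and the history of all rows $>i$. Given these labels, $M'_i$ is uniform on $M_i+R_i$. Now reveal the labels edge by edge, in decreasing order.
\end{proof}

The {\it $b$-band} of a matrix consists of its entries $(i,j)$ with $0<j-i\le b$. Let $\mathcal B_b$ be the event that, for every $i$, every non-zero column supported on $(i,i+b]$ is detected at $i$ during $[0,t]$.

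\begin{corollary}\label{cor:band}
\begin{enumerate}
\item[(a)] Given the ring times, the probability that $\mathcal B_b$ holds and $X_t$ has a prescribed $b$-band is at most the $\pi$-probability of that band.
\item[(b)] There is $C_0\ge1$ such that $\mathcal B_b$ holds with high probability whenever $b$ is of order $n$ and $t\ge C_0b$.
\item[(c)] The time $t_n$ is of order $n$, and the spectral gap is at least $\gamma$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is Lemma~\ref{lem:ps} with $M=1$ and with $p_i$ the projection on $(i,i+b]$. By Lemma~\ref{lem:front}(b), the event $\mathcal B_b$ fails with probability at most $Cnq^be^{Cb-\gamma t}$, which gives (b). Taking $b=n$, we get $\tv(t)\le e^{O(n)-\gamma t}$ for all $t$. As the walk is reversible, this bounds the gap as well as $t_n$. The lower bound for $t_n$ comes from Lemma~\ref{lem:front}(c).
\end{proof}

\section{Supercharacters}\label{sec:sup}

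We recall some facts from \cite{A2,DI,Y}. Fix a non-trivial character $\tet$ of the additive group of $\F$. For a strictly upper triangular matrix $\lambda$, put $\tet_\lambda(x)=\tet(\sum_{i<j}\lambda_{ij}x_{ij})$. These functions form an orthonormal basis of $L^2(U)$. Left and right translations permute them up to scalars, replacing $\lambda$ by the strictly upper part of $g^T\lambda h^T$ with $g,h\in U$.

An {\it arc} is a pair $(i,j)$ with $i<j$, and its {\it length} is $j-i$. A {\it basic pair} $(D,\phi)$ consists of a set $D$ of arcs, no two in the same row or column, and a map $\phi\colon D\to\F^\times$. Every orbit of matrices $\lambda$ contains $\sum_{(i,j)\in D}\phi(i,j)e_{ij}$ for a unique basic pair, and is then denoted by $O_{D,\phi}$. For $\lambda\in O_{D,\phi}$ and $a<b$, the submatrix of $\lambda$ with rows $\le a$ and columns $\ge b$ has rank equal to the number of arcs of $D$ lying in it.

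The {\it elementary character} attached to the arc $(i,j)$ and to $c\in\F^\times$ is induced from the character $\tet(cx_{ij})$ of the subgroup $\{x: x_{ik}=0\text{ for }i<k<j\}$. The {\it supercharacter} $\xi_{D,\phi}$ is the product of the elementary characters given by $(D,\phi)$. Its matrix coefficients span the same space $\mathcal H_{D,\phi}$ as the $\tet_\lambda$ with $\lambda\in O_{D,\phi}$, and each irreducible character occurs in exactly one supercharacter. We set
$$d(D)=\sum_{(i,j)\in D}(j-i-1),\qquad k(D)=\sum_{(i,j)\in D}(j-i).$$
Then $\xi_{D,\phi}(1)=q^{d(D)}$ and $|O_{D,\phi}|\le q^{2d(D)}$. If $D$ is divided into two parts, its orbit is contained in the sum of their orbits.

We say that a function has {\it level at most $r$} if it is a linear combination of functions $x\mapsto\tet(\sum_{k=1}^ru_kxy_k)$, where the $u_k$ are rows and the $y_k$ are columns. These functions form a translation invariant space, spanned by at most $q^{2nr}$ of the $\tet_\lambda$. It contains $\mathcal H_{D,\phi}$ when $|D|\le r$.

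\begin{proposition}\label{prop:degree}
Every irreducible constituent $\rho$ of $\xi_{D,\phi}$ has degree at least $q^{d(D)/7}$.
\end{proposition}

\begin{proof}
We use induction on $n$, and may assume that $d(D)>0$. Let $(i,j)$ be a longest arc, and put $\ell=j-i-1$ and $c=\phi(i,j)$. Every $\lambda\in O_{D,\phi}$ is supported on the $(\ell+1)$-band and has $\lambda_{ij}=c$. So $1+ae_{ij}$ acts in $\rho$ as the scalar $\tet(ca)$, and $1+ae_{ik}$ acts trivially for $k>j$.

Let $H$ and $H'$ be generated by the elements $1+ae_{ik}$ and $1+ae_{kj}$, respectively, with $i<k<j$. Let $P$ and $P'$ be the projections on their fixed spaces in $\rho$. The two subgroups generate a Heisenberg group whose centre acts by a non-trivial character. Hence the image of $P$ has dimension $q^{-\ell}\dim\rho$, and equals the image of $PP'$. The subgroup $U'\cong U_{n-2}(q)$ obtained by omitting the indices $i$ and $j$ normalizes $\rho(H)$. So it acts on the image of $P$, by a representation $\rho'$.

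The matrix coefficients of $\rho'$ are those of $g\mapsto P\rho(g)P'$. They are therefore combinations of the averages of $\tet_\lambda(hgh')$ over $h\in H$ and $h'\in H'$, for $\lambda\in O_{D,\phi}$. Write $h=1+e_i\alpha$ and $h'=1+\beta e_j^T$, so that
$$hgh'=g+e_i\alpha g+g\beta e_j^T+(\alpha g\beta)e_{ij}.$$
Averaging over $\alpha$ forces $\beta_k=-\lambda_{ik}/c$ for $i<k<j$. The average is thus $q^{-\ell}\tet_{\lambda'}(g)$, where $\lambda'$ is obtained from $\lambda$ by deleting the indices $i,j$ and subtracting $\lambda_{aj}\lambda_{ib}/c$ from $\lambda_{ab}$ for $i<a<b<j$.

Now $d(D)$ is the sum over $a$ of the rank of the submatrix of $\lambda$ with rows $<a$ and columns $>a$. On passing to $\lambda'$, each of the $\ell$ terms with $i<a<j$ drops by at most $3$. The terms $a=i,j$, each at most $\ell$, disappear. Of the other terms, only those with $i-\ell\le a<i$ or $j<a\le j+\ell$ can drop, each by at most $1$. The sum therefore drops by at most $7\ell$. By induction, $\dim\rho'\ge q^{d(D)/7-\ell}$, as required.
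\end{proof}

\section{Supercharacter estimates}\label{sec:est}

In this section we fix $\delta>0$, and put $s=\delta n$ and $b=\lfloor c_0n\rfloor$, where $c_0=\min(1,\delta/C_0)/3$. We run the walk on the larger index set $[-n,2n]$; the walk on $U$ is its middle block.

Let $G_1$ be the event that $\mathcal B_{3b}$ holds at time $s$ and that, for each $0\le h\le n$, the submatrix of $X_s$ with rows $(h-b,h]$ and columns $(h+b,h+2b]$ has rank at least $b/2$. By Corollary~\ref{cor:band}, it holds with high probability. We call the time interval $[0,s]$ {\it good} if $G_1$ holds both for its rings and for their time reversal with negated labels. For $x\in U$, let $\kappa(x)$ be the probability that $[0,s]$ is good and the walk on $U$ is at $x$ at time $s$. Then $\kappa\le\mu_s$, the mass of $\kappa$ is $1-o(1)$, and $\kappa(x)=\kappa(x^{-1})$.

Let $\beta_{D,\phi}\le1$ be the norm of convolution by $\kappa$ on $\mathcal H_{D,\phi}$. It is the largest norm of $\rho(\kappa)=\sum_x\kappa(x)\rho(x)$ over the constituents $\rho$ of $\xi_{D,\phi}$.

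\begin{theorem}\label{thm:contract}
There is $c=c(\delta)>0$ such that $\beta_{D,\phi}\le q^{\,n-ck(D)}$ for every basic pair.
\end{theorem}

For the proof we follow the pivots of $X_\tau E$, where $E$ is a subspace of dimension $r$. A ring of edge $i$ preserves $W_h$ for all integers $h\ne i$. So it either leaves the pivots unchanged, or {\it moves} one of them between $i$ and $i+1$. We say that $E$ is {\it confined} as long as $X_\tau E$ remains supported on $[1,n]$. We show that a confined subspace must make many moves in a good interval, and that many moves are unlikely.

\begin{lemma}\label{lem:cross}
If $r\le b/4$, the interval $[0,s]$ is good, and $E$ is confined during $[0,s]$, then there are at least $rb/4$ moves.
\end{lemma}

\begin{proof}
Fix $k$, and let $j(\tau)$ be the $k$th pivot of $X_\tau E$. We claim that it moves at least $b/4$ times. This is clear unless $|j(s)-j(0)|<b/4$, in which case $j(0),j(s)\in(h,h+b]$ for some $0\le h\le n$. Put $N=E+X_s^{-1}W_h$, and consider the number of gaps of $X_\tau N$ which exceed $j(\tau)$. At time $s$ it is zero. At time $0$ it is at least the codimension of $N\cap W_{h+b}$ in $W_{h+b}$, which is at least $b/2-r\ge b/4$.

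Since $j(\tau)$ is always a pivot of $X_\tau N$, no gap can pass it while it stands still. So the number changes only when $j(\tau)$ moves, and then by at most one.
\end{proof}

\begin{lemma}\label{lem:moves}
There is $\theta>0$, depending only on $q$, such that the number $A$ of moves during $[0,t]$ satisfies $\EE[e^{\theta A};\,E\text{ is confined during }[0,t]]\le q^{nr}$ for all $t$.
\end{lemma}

\begin{proof}
Let $B$ be an interval of $11$ indices, and $U_B\cong U_{11}(q)$ the corresponding subgroup. It changes no pivots outside $B$. Suppose that $E$ has $k$ pivots in $B$, and let $Y_B(E)$ count the pairs in $B$ formed by a gap and a larger pivot. Call $B$ {\it mixed} if $0<k<11$, and let $a(E)$ be the number of mixed intervals.

Let $E$ be supported on $[1,n]$. Each pivot occupies each of the $11$ positions in exactly one $B$. So, in the sum over $B$, the pairs counted by $Y_B$ are as many as those in the opposite order. Hence
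$$\sum_BY_B(E)=\tfrac12\sum_Bk(11-k)\ge5a(E).$$
Next, let $g\in U_B$ be uniform, and let $h_j$ be the number of pivots of $gE$ among the first $j$ positions of $B$. Then $Y_B(gE)=\sum_j(\min(j,k)-h_j)$. The vectors of $E$ which vanish before $B$ restrict to a $k$-dimensional subspace of $\F^B$. For a non-zero $y\in\F^B$, the first $j$ entries of $gy$ vanish with probability at most $q^{-j}$. So $\EE q^{k-h_j}\le1+q^{k-j}$, and Jensen's inequality gives
$$\EE\, Y_B(gE)\le\sum_{d\in\mathbb Z}\log_2(1+2^{-|d|})<4.$$

Let $P_B$ denote averaging over $U_B$, and let $\psi(E)=e^{\lambda\Sigma}$, where $\Sigma$ is the sum of the pivots. An element of $U_B$ changes $\Sigma$ and $Y_B$ by the same amount. Therefore, for a small constant $\lambda>0$,
$$\sum_B\Big(1-\frac{P_B\psi(E)}{\psi(E)}\Big)\ge\big(\lambda(5-4)-O(\lambda^2)\big)a(E)\ge\frac\lambda2\,a(E).$$
Let $\Omega$ be the set of $r$-dimensional subspaces supported on $[1,n]$, and let $f$ be a real function vanishing outside $\Omega$. We use the counting measure. As $P_B$ is symmetric, $\langle f,P_Bf\rangle\le\sum f^2P_B\psi/\psi$. Also, the Dirichlet form $\mathcal D$ of the walk dominates a constant multiple of $\sum_B\langle f,(1-P_B)f\rangle$, because the walk on $U_{11}(q)$ has a spectral gap. Hence $\mathcal D(f)\ge c\sum a(E)f(E)^2$.

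Let $\mathcal L$ be the generator of the walk on subspaces, killed outside $\Omega$, with each move given the weight $e^\theta$. It is symmetric, and moves from $E$ occur at rate at most $a(E)$. So
$$\langle f,\mathcal Lf\rangle\le-\mathcal D(f)+(e^\theta-1)\sum a(E)f(E)^2\le0$$
for small $\theta$. The expectation in the statement is $(e^{t\mathcal L}1_\Omega)(E)\le|\Omega|^{1/2}\le q^{nr}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contract}]
The measure $\kappa^{*K}$ is the law of the walk at time $Ks$ on the event that $K$ successive intervals of length $s$ are good. Let $\mathcal N_i$ be the space of columns supported on $(i,n]$ which are not detected at $i$ during $[0,Ks]$. The entries $\le i$ of such a column remain zero, so every subspace of $\mathcal N_i$ is confined.

Let $1\le r\le b/4$. By the two lemmas and a union bound over subspaces, the probability that all the intervals are good and some $\mathcal N_i$ has dimension at least $r$ is at most $nq^{2nr}e^{-\theta Krb/4}$. This is at most $q^{-nr}$ for a suitable constant $K\ge3$. By Lemma~\ref{lem:ps}, the rest of $\kappa^{*K}$ has density at most $q^{nr}$ with respect to $\pi$. So, for a constituent $\rho$ of $\xi_{D,\phi}$, Plancherel's formula and Proposition~\ref{prop:degree} give
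$$\|\rho(\kappa)\|^K=\|\rho(\kappa^{*K})\|\le q^{-nr}+q^{(nr-d(D)/7)/2}.$$
Take $r=\lfloor c_1d(D)/n\rfloor$, where $c_1=\min(1/21,c_0/5)$. Then $\beta_{D,\phi}^K\le2q^{-nr}$, and this also holds if $r=0$. Since $k(D)\le d(D)+n$, we get $\beta_{D,\phi}^K\le q^{3n-c_1k(D)}$.
\end{proof}

For short arcs we need a second estimate, which allows us to sum over all of them at once.

\begin{proposition}\label{prop:short}
Let $m\le b$. Fix a basic pair whose arcs all have length greater than $m$, and divide its arcs into a set $D''$ and $r$ further arcs. Then
$$\sum q^{d(D')/7}\beta_{D,\phi}^2\le q^{d(D'')}\big((n+1)q^{m+r}\big)^{r(n/b+1)},$$
where the sum is over all basic pairs $(D,\phi)$ obtained from the given one by adding a labelled set $D'$ of arcs of length at most $m$.
\end{proposition}

\begin{proof}
Let $\tau$ afford the supercharacter $\xi$ of the given pair, and let $Z$ be the quotient of $U$ which records the $m$-band. The supercharacters of the labelled sets $D'$ factor through $Z$, and no two have a common constituent. By Proposition~\ref{prop:degree}, the sum is therefore at most
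$$\sum_{\sigma\in\operatorname{Irr}(Z)}\dim\sigma\,\|(\sigma\otimes\tau)(\kappa)\|_{\mathrm{HS}}^2=|Z|\sum\kappa(x)\kappa(x')\xi(x^{-1}x'),$$
where $x,x'$ run over the pairs with the same $m$-band.

The elementary character of $(i,j)$ is bounded at $g$ by the number of rows in $\F^{[i,j)}$ fixed by $g$. This is at most $q^{\dim\ker(g-1)}$, since passing to a subquotient does not increase the number of Jordan blocks. So $|\xi(x^{-1}x')|\le q^{d(D'')+r\dim\ker(x'-x)}$. Divide $[1,n]$ into at most $n/b+1$ intervals of length at most $b$. The nullity of $x'-x$ is at most the sum of the nullities of its diagonal blocks.

By Corollary~\ref{cor:band}(a), our sum is thus at most $q^{d(D'')}\prod\EE q^{r\dim\ker Y}$, with one factor for each block, where $Y$ is uniform subject to $Y_{ij}=0$ for $j-i\le m$. Deleting the first $m$ columns and the last $m$ rows of $Y$ leaves a uniform strictly upper triangular matrix, possibly empty. Burnside's lemma and \eqref{eq:orbits} now give $\EE q^{r\dim\ker Y}\le q^{mr}((n+1)q^r)^r$.
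\end{proof}

\section{Saturation}\label{sec:sat}

Let $t=t(n)=O(n)$ be a sequence of times, possibly defined only along a subsequence. We call it {\it saturated} if, for every $\zeta>0$, all sets $S\subseteq U$ with $\pi(S)\le q^{-\zeta n^2}$ satisfy $\mu_t(S)\to0$. Equivalently, $\mu_t\le q^{o(n^2)}\pi$ outside a set of $\mu_t$-measure $o(1)$. We shall eventually show that the walk mixes within time $o(n)$ of any saturated time. Here we prove a zero--one law which implies that $t_n$ is saturated.

\begin{theorem}\label{thm:conc}
Let $t=O(n)$, and let $f\colon U\to\mathbb R$ satisfy $|f(x)-f(x')|\le\operatorname{rank}(x-x')$. Then $F=f(X_t)$ has variance $o(n^2)$.
\end{theorem}

\begin{proof}
Tile space-time by {\it $\ell$-boxes}, each consisting of $\ell$ consecutive edges during $\ell$ units of time. For such a box $Q$, let $R$ be the number of rings on the two adjacent edges during its time interval. Changing the rings in $Q$ changes $F$ by at most $B_Q=\ell+2R$. Indeed, deleting a ring changes $X_t$ by a matrix of rank at most one. Once these $R$ rings are deleted, the product over the time interval is block diagonal, and $Q$ affects only a unitriangular block of size $\ell+1$. It follows that, for $\ell\le n$,
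$$V(\ell):=\sum_Q\EE\Var(F\mid\text{rings outside }Q)\le Cn^2.$$

Let $F=\sum_SF_S$ be the Hoeffding decomposition, indexed by sets $S$ of $1$-boxes. Then $V(\ell)=\sum_S\EE F_S^2\cdot\#\{\ell\text{-boxes meeting }S\}$. So $V(\ell)\ge\Var F$, and $V$ decreases along $1,M,M^2,\ldots$ for any integer $M\ge2$. Given $u$, there is therefore $\ell\in\{1,M,\ldots,M^{u-1}\}$ with $V(\ell)-V(M\ell)\le Cn^2/u$.

Let $Q$ be an $M\ell$-box, and condition on the rings outside it. Put $\bar F=F-\EE F$, and let $\Sigma_Q=\sum_P\EE[\bar F\mid\text{rings in }P]$, where $P$ runs over the $\ell$-boxes in $Q$. The difference $\bar F-\Sigma_Q$ consists of the $F_S$ for which $S$ meets at least two such $P$. Hence, after removing the conditioning,
\begin{equation}\label{eq:additive}
\sum_Q\EE(\bar F-\Sigma_Q)^2\le V(\ell)-V(M\ell)\le Cn^2/u.
\end{equation}
Conditionally, $|\bar F|\le B_Q$, and the terms of $\Sigma_Q$ are independent, centred and bounded by $\EE B_P$. These bounds are all $O(\sqrt M\ell)=O(B_Q/\sqrt M)$, except on an event whose probability tends to $0$ as $M\to\infty$, uniformly in $\ell$.

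For every $\eps>0$ there is $\alpha>0$ with the following property: if $|Y|\le1$ and $\EE(Y-\Sigma)^2\le\alpha$, where $\Sigma$ is a sum of independent centred variables bounded by $\alpha$, then $\EE Y^2\le\eps$. Otherwise the central limit theorem would produce a bounded non-degenerate Gaussian variable. Applying this to $\bar F/B_Q$, with $M$ large, we find that outside the exceptional event the conditional variance of $F$ is at most $\eps B_Q^2+\alpha^{-1}\EE(\bar F-\Sigma_Q)^2$. On that event it is at most $B_Q^2$, and $\EE B_Q^4=O((M\ell)^4)$. Summing over $Q$ and using \eqref{eq:additive}, we obtain
$$\Var F\le V(M\ell)\le C'\eps n^2+Cn^2/(\alpha u).$$
Since $\eps$ and then $u$ are arbitrary, the result follows.
\end{proof}

\begin{corollary}\label{cor:blow}
Let $t=O(n)$ and $\zeta>0$. If $\pi(S)\le q^{-\zeta n^2}$ and $\mu_t(S)\ge\zeta$, then there is a set $S'$ with $\pi(S')\le q^{-\zeta n^2/2}$ and $\mu_t(S')\to1$. In particular, $t_n$ is saturated.
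\end{corollary}

\begin{proof}
Let $f(x)=\min_{x'\in S}\operatorname{rank}(x-x')$ and $S'=\{f\le\zeta n/4\}$. There are at most $q^{\zeta n^2/2}$ matrices of rank at most $\zeta n/4$, which bounds $\pi(S')$. As $f(X_t)$ vanishes with probability at least $\zeta$ and has variance $o(n^2)$, it is $o(n)$ with high probability. If $t_n$ were not saturated, we would thus have $\tv(t_n)\to1$ along a subsequence.
\end{proof}

\section{Frames}\label{sec:frames}

A {\it frame} $M$ of size $r$ consists of {\it cutoffs} $c_1,\ldots,c_r\in[1,n+1]$ and columns $y_k\in\F^{[c_k,n]}$, which may be zero. It is a frame {\it from} a subspace $V\subseteq\F^n$ if each $y_k$ is the restriction of a vector of $V$. A {\it chain} $\bE$ is a sequence of subspaces $E_i\subseteq\F^{(i,n]}$, for $1\le i\le n$, such that $E_i$ restricts into $E_{i+1}$. Chains are closed under sums and intersections, and $U$ acts on frames and on chains. We set
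$$w(\bE)=\sum_i\dim E_i,\qquad S_L(\bE)=\sum_i\dim E_i|_{(i,i+L]}.$$
Since $\dim E_{i+1}\ge\dim E_i-1$, we have $\dim E_i\le\sqrt{2w(\bE)}$.

A frame $M$ generates the chain $E_i=\langle y_k|_{(i,n]}:c_k\le i\rangle$, and this defines $w(M)$ and $S_L(M)$. Considering one row at a time, we see that the orbit of $M$ has $q^{w(M)}$ elements. For a subspace $E\subseteq\F^n$, we put $w(E)=\sum_{i\ge1}\dim E|_{(i,n]}$. The mirror definitions apply to rows.

A {\it slice} is a set of the form $\{x'\in U:(x'-x)E=0,\ F(x'-x)=0\}$, where $x\in U$, $E$ is a space of columns and $F$ is a space of rows. It has {\it order at most $r$} if $\dim E,\dim F\le r$.

\begin{lemma}\label{lem:slice}
The $\pi$-measure of this slice lies between $q^{-w(E)-w(F)}$ and $q^{-w(E)-w(F)+\dim E\dim F}$.
\end{lemma}

\begin{proof}
The linear conditions imposed by $E$ are given by the strictly upper triangular matrices $\lambda$ whose $i$th row lies in $E|_{(i,n]}$ for all $i$. They form a space of dimension $w(E)$, and similarly for $F$. Each column of a matrix in the second space is a truncated element of $F$, so the matrix is determined by its rows at the $\dim F$ leading positions of $F$. The two spaces therefore meet in dimension at most $\dim E\dim F$.
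\end{proof}

The main result of this section is an uncertainty principle: at a saturated time, a chain and its image cannot both be sparse.

\begin{theorem}\label{thm:up}
Let $t$ be saturated, let $L$ be a fixed positive multiple of $n$, and let $0<\eta<1$. There is $\eps>0$ such that, with high probability, $x=X_t$ satisfies
\begin{equation}\label{eq:up}
S_L(\bE)+S_L(x\bE)\ge(1-\eta)w(\bE)
\end{equation}
for every chain with $w(\bE)\le\eps n^2$.
\end{theorem}

Saturation gives this directly for chains which are not too small.

\begin{lemma}\label{lem:large}
There are $\eps>0$ and $\eps_n\to0$ such that, with high probability, \eqref{eq:up} holds for every chain with $\eps_nn^2\le w(\bE)\le\eps n^2$.
\end{lemma}

\begin{proof}
We first count the frames of size $r\ge1$ with a given value $S$ of $S_L$. Let $m=\lfloor\eta L/8\rfloor$ and $\rho_i=\dim E_i|_{(i,i+m]}$. For some residue class modulo $m$, the sum of $m\rho_i$ over the class is at most $S$. For $i$ in this class, the columns with cutoff $\le i$ have rank $\rho_i$ on $(i,i+m]$, which leaves at most $q^{(m+r)\rho_i}$ possibilities for these entries. Each column has at most $m$ other entries. Allowing for the choice of the cutoffs, the class and the ranks, there are at most $q^{S+mr+O(r^2+r\log n)}$ frames.

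Suppose that \eqref{eq:up} fails for $x$ and a chain $\bE$ with $w(\bE)=w$. For each $j$ which is a pivot of some $E_i$ with $j>i+L$, take the least such $i$ and a vector of $E_i$ with pivot $j$. Give this vector the cutoff $i$, and the entry $0$ at $i$. Each such $j$ is a pivot of more than $L$ of the spaces, so after adding zero columns we obtain a frame $M$ of size $r=\lfloor w/L\rfloor$. It generates a subchain of $\bE$ with the same value of $w-S_L$. Hence $S_L(M)+S_L(xM)\le w(M)-\eta w$.

For given frames $M$ and $M'$, we have $\pi(xM=M')\le q^{-w(M)}$. By the count above, the set of such $x$ has $\pi$-measure at most $q^{-\eta w+2mr+O(r^2+r\log n)}$. This is at most $q^{-\eta w/2}$ for $L\le w\le\eps n^2$, if $\eps$ is small. By saturation, the assertion holds with any fixed positive number in place of $\eps_n$, and hence for some sequence $\eps_n\to0$.
\end{proof}

To treat the smaller chains we follow them through time. At each stage, it turns out to be enough to consider subchains of one small chain determined by the past, and these move at the typical speed $v$.

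\begin{proof}[Proof of Theorem \ref{thm:up}]
For real $h$, define
$$\Lambda_h(\bE)=\frac2L\int_{L/2}^L\sum_i\dim(E_i\cap W_{i+h+l})\,dl.$$
Then $w-S_L\le\Lambda_0\le w-S_{L/2}$, and $\Lambda_h(\bE)$ is Lipschitz in $h$ with constant $2w(\bE)/L$. Moreover, $\Lambda_h$ is supermodular on the lattice of chains, and $w$ is modular.

Choose a constant $K$ so that $\tau=t/K$ satisfies $v\tau\le\eta L/32$. Then choose $\zeta>0$ with $2\zeta n/L\le\eta/(16K)$. For $0\le k\le K$, put $h_k=v(K-k)\tau$ and
$$\Delta_k^\theta(\bE)=\Lambda_0(\bE)+\Lambda_{h_k}(X_{k\tau}\bE)-(1+\theta)w(\bE).$$
We may assume that the conclusion of Lemma~\ref{lem:front}(c) holds between any two of the times $k\tau$, and that of Lemma~\ref{lem:large} holds for $L/2$ and $\eta/8$. The former gives $\Lambda_{h_k+\zeta n}(X_{k\tau}\bE)\le\Lambda_0(X_t\bE)$. The latter then gives
\begin{equation}\label{eq:barrier}
\Delta_k^{\eta/4}(\bE)<0\quad\text{for all $k$, whenever }\eps_nn^2\le w(\bE)\le\eps n^2.
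\end{equation}

Let $\theta_k=\eta(1+k/K)/2$. We prove by induction on $k$ that, with high probability, $\Delta_k^{\theta_k}\le0$ on all chains with $w\le\eps n^2$. The case $k=K$ implies the theorem. Saturation and Lemma~\ref{lem:front}(c) imply that $vt\ge n-o(n)$. So $\Lambda_{h_0}=0$, which settles the case $k=0$.

For the inductive step, let $\bV$ maximize $\Delta_k^{\eta/4}$ among the chains with $w\le\eps n^2$, ties being broken by a fixed rule. It is determined by $X_{k\tau}$, and $w(\bV)<\eps_nn^2$ by \eqref{eq:barrier}. Write $x=X_{k\tau}$, $gx=X_{(k+1)\tau}$ and $\Delta=\Delta_{k+1}^{\theta_{k+1}}$. By \eqref{eq:barrier}, we need only consider chains $\bE$ with $w(\bE)<\eps_nn^2$. Supermodularity gives
$$\Delta(\bE)\le\Delta(\bE\cap\bV)+\big(\Delta(\bE+\bV)-\Delta(\bV)\big).$$

The spaces $xV_i$ contain only $q^{o(n)}$ vectors in all, and are independent of $g$. So, with high probability, all these vectors satisfy $\ell_\tau\le(\ell_0-v\tau)_++\zeta n$, in the notation of Lemma~\ref{lem:front}(a). As $\zeta n<L/2$, every subchain $\bV'$ of $\bV$ then has $\Lambda_{h_{k+1}}(gx\bV')\le\Lambda_{h_k-\zeta n}(x\bV')$. Hence $\Delta(\bE\cap\bV)\le\Delta_k^{\theta_k}(\bE\cap\bV)\le0$.

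For the second term, put $w'=w(\bE+\bV)-w(\bV)$. The quantity
$$\dim(x(E_i+V_i)\cap W)-\dim(xV_i\cap W)$$
increases with the subspace $W$, from $0$ to $\dim((E_i+V_i)/V_i)$. Since $g^{-1}W_h\subseteq W_{h-v\tau-\zeta n}$ for all $h$, it follows that
\begin{multline*}
\Lambda_{h_{k+1}}(gx(\bE+\bV))-\Lambda_{h_{k+1}}(gx\bV)\\
\le\Lambda_{h_k}(x(\bE+\bV))-\Lambda_{h_k}(x\bV)+\frac2L(2v\tau+\zeta n)w'.
\end{multline*}
The last summand is at most $\eta w'/4$, and $\theta_{k+1}\ge\eta/2$. So the second term is at most $\Delta_k^{\eta/4}(\bE+\bV)-\Delta_k^{\eta/4}(\bV)$, which is not positive by the choice of $\bV$. This completes the induction.
\end{proof}

\section{Equidistribution of frames}\label{sec:equi}

Lemma~\ref{lem:ps} shows that the walk spreads a frame $M$ over about $q^{S_L(M)}$ values or more. We need this simultaneously for columns and for rows. Their entries propagate in opposite directions, so there is no order in which to reveal the labels, and we argue with entropy instead.

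\begin{theorem}\label{thm:equi}
Let $\delta,\eta>0$, $s=\delta n$ and $L=vs/2$. There is $\eps>0$ with the following property. Let $V$ and $V^*$ be spaces of columns and of rows, of dimension $o(n)$. Then there is an event $G(V,V^*)$ of probability $1-o(1)$ such that
$$\PP\big(X_sM=M',\ NX_s^{-1}=N',\ G(V,V^*)\big)\le q^{-S_L(M)-S_L(N)+\eta nr}$$
for all frames $M$ from $V$ and $N$ from $V^*$ of size $r$, where $1\le r\le\eps n$, and for all $M',N'$.
\end{theorem}

Since $V$ and $V^*$ may depend on $n$ arbitrarily, the term $o(1)$ is uniform once a bound $o(n)$ for the dimensions is given.

\begin{proof}[Proof (first part)]
We choose constants in the following order: a large integer $K$; large integers $T$ and $\ell$; a small $\beta>0$; and small $\alpha,\eps>0$. Put $m=\lfloor\beta n\rfloor$ and $\tau=C_0m$, with $T\tau\le s/2$. Divide $[1,n]$ into {\it blocks} of length $m$, and group these into {\it windows} of $K$ blocks; the last block and the last window may be shorter. The last $T$ intervals of length $\tau$ in $[0,s]$ are the {\it layers}.

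A ring in a layer is {\it late} if its edge joins two windows, or if an adjacent edge has had a late ring earlier in that layer. The other rings are {\it early}. An early ring commutes with all the late rings before it. So in each layer we may perform the early rings first, and this does not change the entries added at those rings. The product of the early rings is block diagonal, with one diagonal block for each window.

Call a block {\it inner} if its distance from both ends of its window exceeds $2\tau+2$. Each window has at most $C_1$ other blocks, where $C_1$ depends only on $q$. Let $G_0$ be the event that the following hold in every layer:
\begin{enumerate}
\item[(i)] each $y\in V$ is detected at each $i$ for which $y|_{(i,i+L]}\ne0$, and the mirror statement holds for $V^*$;
\item[(ii)] $\mathcal B_m$ holds for the rings of the layer;
\item[(iii)] no edge which touches an inner block has a late ring.
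\end{enumerate}
Each holds with high probability. For (i), apply Lemma~\ref{lem:front}(a), with $\zeta$ small, up to the start of the layer, then Lemma~\ref{lem:front}(b), and sum over $q^{o(n)}$ vectors. For (ii), use Corollary~\ref{cor:band}(b). For (iii), note that lateness spreads from edge to edge at rate one.

Fix $M$ and $N$, and put $S=S_L(M)+S_L(N)$ and $\epsilon=\alpha nr$. We shall prove that
\begin{equation}\label{eq:claim}
\PP\big((X_sM,NX_s^{-1})\in\mathcal A,\ G_0\big)\le q^{-\epsilon}\quad\text{whenever }|\mathcal A|\le q^{S-\eta nr}.
\end{equation}
This suffices. Indeed, let $\mathcal A$ be the set of values taken with probability greater than $q^{-S+\eta nr}$, and remove the event in \eqref{eq:claim} from $G_0$, for all $r$, $M$ and $N$. There are only $q^{o(nr)}$ pairs of frames of size $r$, so what remains has probability $1-o(1)$.

Suppose that \eqref{eq:claim} fails. Fix ring times for which the event has conditional probability at least $q^{-\epsilon}$, and condition the labels on this event. All entropies $H$ and mutual informations $I$ refer to the resulting law, which has density at most $q^\epsilon$ with respect to the uniform law $\PP$ of the labels. Let $\omega$ and $\omega'$ be disjoint families of labels, and $Y$ a function of the labels. The density bound implies that
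\begin{gather}
I(\omega;\omega')\le\epsilon,\label{eq:ind}\\
H(Y\mid\omega)\ge h-\epsilon\quad\text{if }\PP(Y=y,\,G_0\mid\omega)\le q^{-h}\text{ always.}\label{eq:min}
\end{gather}

Shorten the columns of $M$ and the rows of $N$ so that each occupies a union of windows. This lowers $S$ by at most $2Kmr$. The {\it state} is the pair of shortened frames, as it evolves under the walk. In a given layer, let $Z$ be the state at the start, and $Z'$ the state after the early rings. For fixed labels, rings act bijectively on states. So, by \eqref{eq:ind}, neither the early nor the late part of a layer lowers the entropy of the state by more than $\epsilon$. That entropy is always at most $2nr$, and at time $s$ it is at most $\log|\mathcal A|$. Hence there is a layer in which
\begin{equation}\label{eq:layer}
H(Z')-H(Z)\le2nr/T+\cO,\qquad H(Z)\le S-\eta nr+\cO.
\end{equation}
Here and below, $\cO$ denotes a quantity bounded by $C(\epsilon+r^2+r\log n)$, where $C$ may depend on $K$, $T$, $\ell$ and $\beta$.

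For a window $J$, let $Z_J=(M_J,N_J)$ be the part of $Z$ in $J$, and $Z_{<J}$ the part in the preceding windows. Let $\omega_J$ be the labels of the early rings in $J$, and put
$$\Delta_J=H(Z'_J\mid Z_{<J})-H(Z_J\mid Z_{<J}).$$
By \eqref{eq:ind}, $H(Z'_J\mid Z'_{<J})\ge H(Z'_J\mid Z_{<J},\omega_{<J})\ge H(Z'_J\mid Z_{<J})-\epsilon$. Therefore
\begin{equation}\label{eq:sumdelta}
\sum_J\Delta_J\le2nr/T+\cO.
\end{equation}
We continue after a lemma about a single window.
\renewcommand{\qedsymbol}{}
\end{proof}

Fix $J$, and let all entropies be conditional on $Z_{<J}$. Let $M_a$ and $N_a$ be the parts of $M_J$ and $N_J$ in the $a$th block of $J$; primes denote values after the early rings. Let $Y$ be of the form $(M_{\ge a},N_{\le c})$, where either component may be empty. Then $Y'$ is the image of $Y$ under a bijection which depends only on $\omega_J$. So $H(Y')-H(Y)=I(Y';\omega_J)-I(Y;\omega_J)$. Comparing with the case $Y=Z_J$ and using \eqref{eq:ind}, we get
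\begin{equation}\label{eq:factor}
-\epsilon\le H(Y')-H(Y)\le\Delta_J+\epsilon.
\end{equation}

\begin{lemma}\label{lem:cell}
If the blocks $a$ and $c$ are inner, then
$$I(M_a;N_c\mid M_{>a},N_{<c})\le\Delta_J+6Kmr/\ell+\cO.$$
\end{lemma}

\begin{proof}
Let $Y=(M_{>a},N_{<c})$. Take $\ell+1$ copies $(M_a^{(k)},N_c^{(k)})$ of $(M_a,N_c)$, for $0\le k\le\ell$, which are conditionally independent given $(Z_{<J},Y,\omega_J)$. Let $\bM$ be formed by the columns of the $\ell$ differences $M_a^{(k)}-M_a^{(0)}$, and $\bN$ by the rows of the differences $N_c^{(k)}-N_c^{(0)}$. The contribution of $Y$ cancels in these differences. So the early rings send them to $\bM'=g_a\bM$ and $\bN'=\bN g_c^{-1}$, where $g_a$ and $g_c$ are diagonal blocks of the product of those rings. By \eqref{eq:factor},
\begin{equation}\label{eq:upper}
\begin{split}
H(\bM',\bN')&\le H(Y')+(\ell+1)H(M'_a,N'_c\mid Y')\\
&\le H(Y')+(\ell+1)\big(H(M_a,N_c\mid Y)+\Delta_J\big)+\cO.
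\end{split}
\end{equation}

The pair $g=(g_a,g_c)$ lies in a group $\Gamma$, which is $U_m(q)^2$ if $a\ne c$, and $U_m(q)$ if $a=c$. By (ii), (iii), Corollary~\ref{cor:band}(a) and \eqref{eq:min}, we have $H(g)\ge\log|\Gamma|-\epsilon$. By \eqref{eq:ind} and conditional independence, $Y$ and the copies together carry at most $(\ell+2)\epsilon$ information about $\omega_J$. So $H(g\mid\bM,\bN)\ge\log|\Gamma|-\cO$. Given $(\bM,\bN)$, the pair $(\bM',\bN')$ determines $g$ up to the stabilizer. Using Lemma~\ref{lem:slice} when $a=c$, and then \eqref{eq:orbits}, we deduce that
\begin{align*}
H(\bM',\bN')&\ge\EE\log|U_m(q)\bM|+\EE\log|\bN U_m(q)|-\cO\\
&\ge H(\bM)+H(\bN)-\cO.
\end{align*}
Conditioning on $Y$, $\omega_J$ and the copy $k=0$ gives $H(\bM)\ge\ell H(M_a\mid Y,\omega_J)\ge\ell H(M_a\mid Y)-\cO$, and similarly for $\bN$. Comparison with \eqref{eq:upper} yields
$$\ell\, I(M_a;N_c\mid Y)\le\ell\Delta_J+\big(H(Y')+H(M_a,N_c\mid Y)+\Delta_J\big)+\cO.$$
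Each of the three terms in parentheses is at most $2Kmr$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equi} (second part)]
By the chain rule, $I(M_J;N_J)$ is the sum over all $a$ and $c$ of the informations in Lemma~\ref{lem:cell}. For fixed $a$ they add up to at most $H(M_a)\le mr$, and likewise for fixed $c$. Hence
$$I(M_J;N_J)\le K^2\Delta_J+6K^3mr/\ell+2C_1mr+\cO.$$

Write $S_L=\sum_i\rho_i$ for the shortened frame $M$, and $S_L=\sum_i\rho_i^*$ for the shortened frame $N$, as in the definition. By (i) and (iii), if $i$ lies in an inner block of $J$, then the values of row $i+1$ of $M_J$ at the early rings of edge $i$ span a space of dimension at least $\rho_i$. So Lemma~\ref{lem:ps} and \eqref{eq:min} give $H(M'_J)\ge\sum_{i\in J}\rho_i-C_1mr-\epsilon$. The mirror bound holds for $N'_J$. By \eqref{eq:factor}, we conclude that
\begin{align*}
H(Z_J)&=H(M_J)+H(N_J)-I(M_J;N_J)\\
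&\ge\sum_{i\in J}(\rho_i+\rho_i^*)-(K^2+2)\Delta_J-6K^3mr/\ell-4C_1mr-\cO.
\end{align*}
These entropies are conditional on $Z_{<J}$, so their sum over the at most $2n/(Km)$ windows is $H(Z)$. By \eqref{eq:layer} and \eqref{eq:sumdelta},
$$\eta nr\le\Big(\frac{8C_1}K+\frac{2(K^2+2)}T+\frac{12K^2}\ell+2K\beta\Big)nr+\cO.$$
This is false if the constants are chosen in the stated order. So \eqref{eq:claim} holds.
\end{proof}

\section{Functions of low level}\label{sec:level}

We now show that, shortly after a saturated time, the walk has little correlation with functions of low level.

\begin{theorem}\label{thm:level}
Let $t$ be saturated, let $\delta,\eta>0$, and put $s=\delta n$. There is a measure $\nu\le\mu_{t+2s}$ of mass $1-o(1)$ such that $\nu\le q^{o(n^2)}\pi$ and
$$\nu(|g|)\le q^{\eta nr}\|g\|_2$$
for every $r\ge0$ and every function $g$ of level at most $r$.
\end{theorem}

We use an inequality on the space $\mathcal M$ of all linear maps between two finite-dimensional spaces over $\F$. Its characters are indexed by linear maps in the opposite direction. We write $f^{=d}$ for the part of the Fourier expansion of $f$ indexed by maps of rank $d$, and say that $f$ has {\it degree at most $d$} if no larger rank occurs. A {\it $d$-restriction} is a coset of a subspace $\{y\in\mathcal M:yE=0,\ Fy=0\}$ with $\dim E+\dim F=d$.

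\begin{theorem}[{\cite[Theorem~1.14]{EvKL}}]\label{thm:ekl}
Let $f\colon\mathcal M\to\{0,1\}$ have mean at most $a$ on every $d$-restriction, and let $\ell\ge4$ be a power of $2$. Then $\|f^{=d}\|_2^2\le q^{460d^2\ell}\,\EE[f]\,a^{1-2/\ell}$.
\end{theorem}

Let $h$ be a probability density on $\mathcal M$ which is bounded by $B\ge2$ and has mean at most $A$ on every $d$-restriction. Then every $g$ of degree at most $d$ satisfies
\begin{equation}\label{eq:ekl}
\EE[h|g|]\le C\sqrt{d+1}\,(\log B)\,q^{230d^2\ell}A^{1/2}B^{1/\ell}\|g\|_2.
\end{equation}
Indeed, the set $\{h<1\}$ contributes at most $\|g\|_2$. Divide the rest into $O(\log B)$ sets, on each of which $2^j\le h<2^{j+1}$ and $g$ lies in a fixed quadrant. The indicator $f$ of such a set has mean at most $2^{-j}$, and mean at most $2^{-j}A$ on every $d'$-restriction with $d'\le d$. Since $\EE[fh|g|]\le2^{j+2}|\EE[fg]|$, Theorem~\ref{thm:ekl} and the Cauchy--Schwarz inequality give \eqref{eq:ekl}.

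Let $K$ be a large integer, and let $\zeta>0$ be small in terms of $K$. Put $L=vs/2$. By saturation and Theorem~\ref{thm:up}, we may restrict $\mu_t$ to a set of measure $1-o(1)$ on which its density is at most $q^{o(n^2)}$, and whose points $x$ satisfy
\begin{equation}\label{eq:good}
S_L(M)+S_L(xM)\ge w(M)-\zeta nr,\qquad S_L(N)+S_L(Nx)\ge w(N)-\zeta nr
\end{equation}
for all column frames $M$ and row frames $N$ of size $r\le\eps_0n$. Here $\eps_0>0$ is a constant.

Divide $[1,n]$ into intervals $I_1,\ldots,I_K$ whose lengths differ by at most one. Let $R\le n/(2K)$, and let $V=\bigoplus V_a$ and $V^*=\bigoplus V_a^*$, where $V_a$ and $V_a^*$ are $R$-dimensional spaces of columns and rows supported on $I_a$. The {\it cell of order $R$} defined by $V$, $V^*$ and $x$ consists of the elements of the corresponding slice which have the same diagonal blocks as $x$.

We decompose the restricted measure greedily. While the remaining measure $\sigma$ has mass at least $1/n$, choose a cell $p$, of order $R$, which maximizes $\sigma(p)q^{-\zeta nR}/\pi(p)$. Remove the restriction of $\sigma$ to $p$, and let $\nu_p$ be this restriction, normalized to have mass one. The cells of order $0$ partition $U$, so the maximum is at least $1/n$. Consequently, uniformly in $p$:
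\begin{enumerate}
\item[(P1)] $R=o(n)$, and $\nu_p\le q^{o(n^2)}\pi(\,\cdot\mid p)$;
\item[(P2)] $\nu_p(p')\le q^{\zeta nd}\pi(p'\mid p)$ for every cell $p'\subseteq p$ of order $R+d$.
\end{enumerate}
In the next two lemmas we fix one of these cells $p$, with its spaces $V,V^*$ and a point $x$ in the support of $\nu_p$. We suppose that $1\le r\le\eps n$, where $\eps$ is small in terms of the preceding constants, and put $r'=4K^2r$. Let $\mathcal S$ be the set of slices through $x$ defined by subspaces $E\subseteq V$ and $F\subseteq V^*$ of dimension at most $r'$. It has $q^{o(nr)}$ elements.

\begin{lemma}\label{lem:reduce}
If $g$ has level at most $r$, then
$$\nu_p(|g|)^2\le q^{(4K\zeta+5/K)nr}\sum_{\mathfrak b\in\mathcal S}\pi(|g|^2\mid\mathfrak b).$$
\end{lemma}

\begin{proof}
The space $\mathcal M=\Hom(\F^n/V,(V^*)^\perp)$ is the direct sum of its blocks $\mathcal M_{ac}$, and $p=x+\bigoplus_{a<c}\mathcal M_{ac}$. Pull back $g$ and the density of $\nu_p$ along the projection of $\mathcal M$ on the blocks with $a<c$. Then $g$ has degree at most $d=Kr$. Every $d$-restriction is a disjoint union of finer restrictions which project onto cells of order $R+d$. So \eqref{eq:ekl} applies with $A=q^{\zeta nd}$ and $B=q^{o(n^2)}$. Taking $\ell$ between $\zeta n/(460d)$ and $\zeta n/(230d)$, we get
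\begin{equation}\label{eq:step1}
\nu_p(|g|)^2\le q^{4K\zeta nr}\pi(|g|^2\mid p).
\end{equation}

Next we lower the order of the cell. For $0\le j\le R$, choose subspaces $E_a\subseteq V_a$ and $F_a\subseteq V_a^*$ of dimension $j$, uniformly and independently. Let $\Phi(j)$ be the expected mean of $|g|^2$ on the resulting cell through $x$. The function $|g|^2$ has level at most $2r$. Consider one of its terms, $x'\mapsto\tet(\sum_{k\le2r}u_kx'y_k)$. Its mean on the cell is its value at $x$ if the tensor $\sum_ku_k\otimes y_k$, taken modulo $F=\bigoplus F_a$ and $E=\bigoplus E_a$, vanishes in all blocks with $a<c$. Otherwise its mean is zero.

This condition depends only on the intersections of each $E_a$ with $\langle y_k|_{I_a}\rangle$, and of each $F_a$ with $\langle u_k|_{I_a}\rangle$. By M\"obius inversion, its indicator is a linear combination of indicators of events of the following kind: each $E_a$ and each $F_a$ contains a given subspace of dimension at most $2r$. A given $e$-dimensional subspace of $V_a$ lies in $E_a$ with probability $\prod_{i=0}^{e-1}(q^j-q^i)/(q^R-q^i)$. So $\Phi(j)$ is a polynomial in $q^j$ of degree at most $4Kr$. By Lagrange interpolation,
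\begin{equation}\label{eq:step2}
\pi(|g|^2\mid p)=\Phi(R)\le(4Kr+1)q^{4KrR}\max_{j\le\min(R,4Kr)}\Phi(j),
\end{equation}
and the factor in front is $q^{o(nr)}$.

Finally, we release the diagonal blocks. Consider one of the cells above with $j\le4Kr$, and the slice $\mathfrak b\in\mathcal S$ with the same spaces $E$ and $F$. Expand $|g|^2$ in characters of the affine space $\mathfrak b$. Every coefficient has modulus at most $\pi(|g|^2\mid\mathfrak b)$. A character which contributes to the mean on the cell comes from a tensor of rank at most $2r$ which, modulo $F$ and $E$, is block lower triangular. The character is determined by the diagonal blocks of this tensor, and their ranks add up to at most $2r$. So there are at most $(Kq^{2\lceil n/K\rceil})^{2r}$ such characters. Together with \eqref{eq:step1} and \eqref{eq:step2}, this proves the lemma.
\end{proof}

Let $P$ and $Q$ be independent copies of $X_s$. Let $G_p$ be the event that $G(xV,V^*)$ holds for $P$ and $G(V,V^*x)$ holds for $Q$. These are the events of Theorem~\ref{thm:equi}, with $\zeta$ in place of $\eta$. For $\mathfrak b\in\mathcal S$, define a function on $U$ by
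$$h_{\mathfrak b}=\EE\big[1_{G_p}1_{P\mathfrak bQ^{-1}}\big]/\pi(\mathfrak b).$$

\begin{lemma}\label{lem:moment}
We have $\|h_{\mathfrak b}\|_K\le q^{5\zeta nr'}$.
\end{lemma}

\begin{proof}
For $j<K$, the function $h_{\mathfrak b}^{\,j}$ is a non-negative combination of indicators of slices of order at most $Kr'$. So, by induction on $j$, it suffices to show that $\pi(h_{\mathfrak b}\mid\mathfrak a)\le q^{5\zeta nr'}$ for every such slice $\mathfrak a$.

Let $\mathfrak a$ be defined by $x_1,E_1,F_1$, and $\mathfrak b$ by $x,E,F$. The slice $P\mathfrak bQ^{-1}$ is defined by $PxQ^{-1}$, $QE$ and $FP^{-1}$. Suppose that it meets $\mathfrak a$. The subspaces
$$E^{(i)}=\{y\in E:(Qy)|_{[i,n]}\in E_1|_{[i,n]}\}$$
increase with $i$, and $E^{(n+1)}=E$. Take a basis of $E$ adapted to them, and give each basis vector, as its cutoff, the least $i$ for which it lies in $E^{(i)}$. After adding zero columns, we have a frame $M$ from $E$, of size $r'$, such that $M_1=QM$ is a frame from $E_1$. Moreover,
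$$w(E_1)+w(QE)-w(E_1+QE)=\sum_i\dim E^{(i+1)}|_{(i,n]}\le w(M)+r'.$$
The mirror construction gives a frame $N$ from $F$ such that $N_1=NP^{-1}$ is a frame from $F_1$. By Lemma~\ref{lem:slice},
$$\frac{\pi(\mathfrak a\cap P\mathfrak bQ^{-1})}{\pi(\mathfrak a)\pi(\mathfrak b)}\le q^{w(M)+w(N)+2r'+(K+1)^2r'^2}.$$

Applying a common element of the two slices to $M_1$ and $N_1$, we see that
$$P(xM)=x_1M_1,\quad NP^{-1}=N_1,\qquad QM=M_1,\quad(Nx)Q^{-1}=N_1x_1.$$
Now fix $(M,M_1,N,N_1)$. By Theorem~\ref{thm:equi} and \eqref{eq:good}, the probability that these equations and $G_p$ hold is at most
$$q^{-S_L(xM)-S_L(N)-S_L(M)-S_L(Nx)+2\zeta nr'}\le q^{-w(M)-w(N)+4\zeta nr'}.$$
There are $q^{O(Kr'^2+r'\log n)}$ quadruples of frames from $E$, $E_1$, $F$ and $F_1$. Summing over them gives the required bound, as $\eps$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}]
Let $Y$ have law $\nu_p$ and be independent of $P$ and $Q$. Let $\nu'_p$ be the law of $PYQ^{-1}$ on the event $G_p$. Define $\nu$ to be the sum of the $\nu'_p$, each multiplied by the mass removed with $p$. Then $\nu\le\mu_{t+2s}$, its mass is $1-o(1)$, and $\nu\le q^{o(n^2)}\pi$. This gives the required inequality for $r=0$ and for $r>\eps n$.

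For $1\le r\le\eps n$, apply Lemma~\ref{lem:reduce} to the function $y\mapsto g(PyQ^{-1})$. By the Cauchy--Schwarz inequality,
$$\nu'_p(|g|)^2\le q^{(4K\zeta+5/K)nr}\sum_{\mathfrak b\in\mathcal S}\pi(h_{\mathfrak b}|g|^2).$$
Since $\|g\|_\infty^2\le q^{2nr}\|g\|_2^2$, H\"older's inequality gives $\pi(h_{\mathfrak b}|g|^2)\le\|h_{\mathfrak b}\|_K\,q^{2nr/K}\|g\|_2^2$. Hence, by Lemma~\ref{lem:moment},
$$\nu'_p(|g|)^2\le q^{(4K\zeta+20K^2\zeta+7/K+o(1))nr}\|g\|_2^2.$$
It remains to choose $K$ large and then $\zeta$ small.
\end{proof}

\section{The cutoff}\label{sec:cutoff}

We can now combine Theorem~\ref{thm:level} with the estimates of Section~\ref{sec:est}.

\begin{theorem}\label{thm:mix}
If $t$ is saturated, then $\tv(t+\delta n)\to0$ for every $\delta>0$.
\end{theorem}

\begin{proof}
As $\delta$ is arbitrary, it is enough to prove that $\tv(t+18s)\to0$, where $s=\delta n$. Let $\kappa$, $b$ and $c$ be as in Section~\ref{sec:est}. Let $u_0$ be an integer so large that $\eps=1/u_0$ satisfies $47\eps\le2c$ and $q^{24\eps/c}<e^{\gamma\delta}$. Choose $0<\alpha<1$ with $\alpha(n/b+1)\le\eps$ for large $n$. Let $\nu$ be given by Theorem~\ref{thm:level} for $\eta=\eps\alpha^{u_0}$. Let $f$ be its density, and $f_{D,\phi}$ the component of $f$ in $\mathcal H_{D,\phi}$. We claim that
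\begin{equation}\label{eq:final}
\|\kappa^{*15}*f\|_2^2\le\sum_{D,\phi}\beta_{D,\phi}^{30}\|f_{D,\phi}\|_2^2\le q^{48\eps n/c}.
\end{equation}

For any fixed $\eps'>0$, the terms with $k(D)>\eps'n^2$ contribute $o(1)$, by Theorem~\ref{thm:contract} and the bound $f\le q^{o(n^2)}$. So let $k=k(D)\le\eps'n^2$, where $\eps'$ is small. For some $1\le u\le u_0$, the set $D''$ of arcs with lengths in $(\alpha^{u+1}n,\alpha^un]$ has $k(D'')\le\eps k$. Let $D'$ be the set of shorter arcs, and let $r\le k/(\alpha^un)$ be the number of longer arcs.

For every $\lambda$, Theorem~\ref{thm:level} and duality show that the projection of $f\overline{\tet_\lambda}$ on the functions of level at most $r$ has norm at most $q^{\eta nr}\le q^{\eps k}$. Letting $\lambda$ run over the orbit of the labelled set $D'\cup D''$, we obtain
$$\|f_{D,\phi}\|_2^2\le q^{2d(D')+4\eps k}.$$

Fix $k$, $u$ and the labelled arcs outside $D'$. Apply Proposition~\ref{prop:short} with $m=\lfloor\alpha^{u+1}n\rfloor\le b$. If $\eps'$ is small, then $r+\log(n+1)\le m$, and the bound in that proposition is at most $q^{3\eps k}$. Summing over the labelled sets $D'$, we find that
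$$\sum q^{2d(D')}\beta_{D,\phi}^{28}\le\Big(\sum q^{d(D')/7}\beta_{D,\phi}^2\Big)^{14}\le q^{42\eps k}.$$
There are at most $(qn^2)^{k/m}\le q^{\eps k}$ choices for the labelled arcs outside $D'$. We bound the remaining factor $\beta_{D,\phi}^2$ by Theorem~\ref{thm:contract}. The terms with given $k$ and $u$ then contribute at most
$$q^{47\eps k}\min(1,q^{2n-2ck})\le q^{47\eps n/c}.$$
There are $O(n^2)$ pairs $(k,u)$, and \eqref{eq:final} follows.

The measure $\mu_s*\kappa^{*15}*\nu$ is dominated by $\mu_{t+18s}$ and has mass $1-o(1)$. By \eqref{eq:final} and Corollary~\ref{cor:band}(c), its density differs from a constant by at most $e^{-\gamma\delta n}q^{24\eps n/c}=o(1)$ in $L^2$. Hence $\tv(t+18s)\to0$.
\end{proof}

This brings us to the main theorem.

\begin{theorem}\label{thm:main}
For every prime power $q$ and every $0<\delta<1$, properties {\rm(C1)} and {\rm(C2)} hold. In particular, the random walk on $U_n(q)$ has a total variation cutoff as $n\to\infty$.
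\end{theorem}

\begin{proof}
The time $t_n$ is of order $n$ by Corollary~\ref{cor:band}(c), and is saturated by Corollary~\ref{cor:blow}. So Theorem~\ref{thm:mix} gives (C1).

Let $t=(1-\delta)t_n$. If $t$ were saturated along some subsequence, Theorem~\ref{thm:mix} would give $\tv(t_n)\to0$ along it, whereas $\tv(t_n)=1/2$. So there is $\zeta>0$ such that, for every large $n$, some set $S$ has $\pi(S)\le q^{-\zeta n^2}$ and $\mu_t(S)\ge\zeta$. Corollary~\ref{cor:blow} now gives (C2), with $c=\zeta/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A1} C. A. M. Andr\'e, {\it Basic characters of the unitriangular group}, J. Algebra {\bf 175} (1995), 287--319.

\bibitem{A2} C. A. M. Andr\'e, {\it Basic characters of the unitriangular group (for arbitrary primes)}, Proc. Amer. Math. Soc. {\bf 130} (2002).

\bibitem{AN} C. A. M. Andr\'e and A. M. Neto, {\it A supercharacter theory for the Sylow $p$-subgroups of the finite symplectic and orthogonal groups}, arXiv:0810.3761.

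\bibitem{ADS} E. Arias-Castro, P. Diaconis and R. Stanley, {\it A super-class walk on upper-triangular matrices}, J. Algebra {\bf 278} (2004), 739--765.

\bibitem{B} O. Blondel, {\it Front progression for the East model}, Stochastic Process. Appl. {\bf 123} (2013), 3430--3465.

\bibitem{CS} G.-Y. Chen and L. Saloff-Coste, {\it Comparison of cutoffs between lazy walks and Markovian semigroups}, J. Appl. Probab. {\bf 50} (2013), 943--959.

\bibitem{CP} D. Coppersmith and I. Pak, {\it Random walk on upper triangular matrices mixes rapidly}, Probab. Theory Related Fields {\bf 117} (2000), 407--417.

\bibitem{DI} P. Diaconis and I. M. Isaacs, {\it Supercharacters and superclasses for algebra groups}, Trans. Amer. Math. Soc. {\bf 360} (2008), 2359--2392.

\bibitem{ElKL} D. Ellis, G. Kindler and N. Lifshitz, {\it An analogue of Bonami's lemma for functions on spaces of linear maps, and 2-2 games}, arXiv:2209.04243.

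\bibitem{EvKL} S. Evra, G. Kindler and N. Lifshitz, {\it Polynomial Bogolyubov for special linear groups via tensor rank}, arXiv:2404.00641.

\bibitem{GLM} S. Ganguly, E. Lubetzky and F. Martinelli, {\it Cutoff for the East process}, Comm. Math. Phys. {\bf 335} (2015), 1287--1322.

\bibitem{GM} S. Ganguly and F. Martinelli, {\it Upper triangular matrix walk: cutoff for finitely many columns}, arXiv:1612.08741.

\bibitem{GPW} M. G\"o\"os, T. Pitassi and T. Watson, {\it Query-to-communication lifting for BPP}, SIAM J. Comput. {\bf 49} (2020).

\bibitem{HHS} J. Hermon, X. Huang and J. Salez, {\it Cutoff for random walks on nilpotent groups}, arXiv:2610.35561.

\bibitem{HO} J. Hermon and S. Olesker-Taylor, {\it Cutoff for random walks on upper triangular matrices}, arXiv:1911.02974.

\bibitem{H} X. Huang, {\it Conjugacy-invariant random walks on nilpotent groups}, arXiv:2601.03384.

\bibitem{KZ} A. Kupavskii and D. Zakharov, {\it Spread approximations for forbidden intersections problems}, Adv. Math. {\bf 445} (2024).

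\bibitem{N} E. Nestoridi, {\it Super-character theory and comparison arguments for a random walk on the upper triangular matrices}, J. Algebra {\bf 521} (2019).

\bibitem{NS} E. Nestoridi and A. Sly, {\it The random walk on upper triangular matrices over $\mathbb Z/m\mathbb Z$}, arXiv:2012.08731.

\bibitem{PS} Y. Peres and A. Sly, {\it Mixing of the upper triangular matrix walk}, Probab. Theory Related Fields {\bf 156} (2013), 581--591.

\bibitem{Sa} J. Salez, {\it Cutoff for non-negatively curved Markov chains}, J. Eur. Math. Soc. {\bf 26} (2024).

\bibitem{SX} P. Sarnak and X. Xue, {\it Bounds for multiplicities of automorphic representations}, Duke Math. J. {\bf 64} (1991), 207--227.

\bibitem{St} R. Stong, {\it Random walks on the groups of upper triangular matrices}, Ann. Probab. {\bf 23} (1995), 1939--1949.

\bibitem{Y} N. Yan, {\it Representation theory of the finite unipotent linear groups}, PhD thesis, University of Pennsylvania, 2001.

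\end{thebibliography}

\end{document}
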